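\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Lside}{\mathsf{L}}
\newcommand{\Rside}{\mathsf{R}}

\title{The Competitive Ratio of Online Vertex Cover via Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the competitive ratio of online fractional vertex cover when all vertices arrive online. In 2015, Wang and Wong gave a $1.901$-competitive algorithm for this generalization of ski rental, and the best lower bound to date is $1.824$. We prove that their algorithm is optimal. The ratio is exactly
$$\beta = 1+\frac{e}{2\sinh k^*} = 1.90076\ldots, \qquad \text{where $k^*>1$ solves } k^*=\coth k^*.$$
The lower bound holds against randomized algorithms, and already on complete bipartite graphs. Hence $\beta$ is also the optimal ratio for integral covers of bipartite graphs whose sides are announced. If the sides are not announced, we show that the optimal integral ratio is $2$.

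The main proof builds on the method of Azar, Cohen and Roytman, which obtains online lower bounds from feasible dual solutions. Our linear program describes a tree of inputs generated by a random walk, and the dual variables are escape probabilities of the walk. A dual solution on a tree of inputs also improves the hardness of fully online matching from $0.613$ to $0.6094$.
\end{abstract}

\section{Introduction}
Azar, Cohen and Roytman~\cite{ACR17} proposed a general way to prove that an online problem is hard. One chooses a family of inputs, writes a linear program satisfied by the decisions of every algorithm on that family, and exhibits a feasible dual solution. They obtained tight bounds in this way for three problems, including a generalization of ski rental. They also noted that the method reproduces the known bounds for the two-sided model of Wang and Wong~\cite{WW15}, in which every vertex of a graph arrives online. Those bounds were not tight. In this work we use duality to settle the covering problem in that model.

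For a minimization problem, an algorithm is \emph{$c$-competitive} if there is a constant $a$ such that $\E[ALG(\sigma)]\le c\cdot OPT(\sigma)+a$ for every input $\sigma$. For a maximization problem we require $\E[ALG(\sigma)]\ge c\cdot OPT(\sigma)-a$. The input does not depend on the random choices of the algorithm. We consider three problems.

{\bf Fractional Vertex Cover:} The vertices of a graph arrive one at a time, each with its edges to earlier vertices. The algorithm maintains values $y_v\in[0,1]$, which may only increase, such that $y_u+y_v\ge 1$ on every edge seen so far. Its cost is $\sum_v y_v$. Ski rental is the special case of a complete bipartite graph in which one side arrives first, and its ratio is $\frac{e}{e-1}$~\cite{KMMO94}. For general arrivals, the greedy algorithm is $2$-competitive. Wang and Wong~\cite{WW15} improved this to $1.901$ and proved a lower bound of $1.753$, which Lu~\cite{L26} recently raised to $1.824$. The remaining gap is recorded in~\cite{TZ26,BGPZ26}.

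{\bf Integral Vertex Cover:} Here the values must be $0$ or $1$, and the algorithm may be randomized. If the graph is bipartite and each vertex arrives with the name of its side, then fractional algorithms can be rounded without loss~\cite{WW15}. The rounding uses the names of the sides, and it gives nothing without them.

{\bf Fully Online Matching:} In this model, due to Huang et al.~\cite{HKTWZZ20}, vertices arrive online and later depart. An edge can be matched only while both of its endpoints are present, and the goal is a large matching. The best fractional algorithms are about $0.6$-competitive, and it is known that no algorithm beats $0.613$~\cite{TZ22,HTWZ26}.

\subsection*{Contributions and Techniques}
Let $k^*=1.19967\ldots$ be the solution of $k=\coth k$ with $k>1$, and let
$$\alpha^*=\frac{e}{2\sinh k^*}=0.90076\ldots,\qquad \beta=1+\alpha^*.$$
The first of the following results is our main one.
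\begin{enumerate}
\item {\bf Fractional Vertex Cover:} No algorithm has a competitive ratio below $\beta$, even on complete bipartite graphs with announced sides (Theorem~\ref{thm:main}). This is exactly the ratio of the algorithm of~\cite{WW15}, which works on all graphs.

\item {\bf Integral Vertex Cover:} On bipartite graphs with announced sides, the optimal randomized ratio is therefore $\beta$ as well. Without the announcement it is $2$, both on bipartite and on general graphs (Theorem~\ref{thm:integral}).

\item {\bf Fully Online Matching:} No algorithm is $0.6094$-competitive, even on bipartite graphs (Theorem~\ref{thm:fully}). This narrows the gap for the problem but does not close it.
\end{enumerate}
Two remarks help to place these results.
\begin{itemize}
\item {\bf Fractional versus Randomized:} Replacing each decision of a randomized algorithm by its expectation gives a deterministic fractional algorithm with the same expected value on every input. In Theorems~\ref{thm:main} and~\ref{thm:fully} it thus suffices to treat such algorithms.

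\item {\bf Covering versus Matching:} The algorithm of~\cite{WW15} also maintains a $\frac1\beta$-competitive fractional matching, and Tang~\cite{T26} proved this optimal. That theorem does not bound covering algorithms, which need not maintain a matching online. Indeed, the greedy matching is a maximum matching on all the inputs of Theorem~\ref{thm:main}.
\end{itemize}

The inputs of Theorem~\ref{thm:main} are complete bipartite graphs whose two sides grow in turn. The same kind of input is used in~\cite{WW15,L26}. The difficulty is to choose the distribution of the turning points and to bound all algorithms against it. We let a random walk on an interval decide which side grows. The walk usually keeps its direction but occasionally reverses, and the end at which it stops determines which side serves as the offline cover.

The odds of the two outcomes are read off from the function that defines the Wang--Wong algorithm. With these odds, the probabilities that the walk never returns to a given state form a feasible dual solution. Its value is governed by a branching process, in which old vertices cause new ones to arrive. The Wang--Wong function has a free parameter, and we set it so that the branching process is critical. The first and last generations then become negligible, and a single summation by parts evaluates the dual solution.

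\subsection*{Related Work}
Linear programs over trees of inputs were used to study randomized online algorithms by Lund and Reingold~\cite{LR94}. Our passage from algorithms to input distributions is Yao's principle~\cite{Y77}.

{\bf Vertex Cover:} When one side of a bipartite graph is known in advance, the optimal ratio is $\frac{e}{e-1}$; see~\cite{BJN07,WW15}. When edges arrive instead of vertices, Tang and Zhang~\cite{TZ26} showed that no algorithm beats $2$. Of these three arrival models, general vertex arrival was the one left open. The functions in Claim~\ref{cla:f} and the upper bound in Appendix~\ref{apx:alg} are due to Wang and Wong~\cite{WW15}.

{\bf Matching:} Karp, Vazirani and Vazirani~\cite{KVV90} found the optimal ratio $1-\frac1e$ for one-sided arrivals. For fully online matching, the hardness bound was improved to $0.6297$ by Eckl et al.~\cite{EKLS21} and then to $0.613$ by Tang and Zhang~\cite{TZ22}. Section~\ref{sec:fully} follows the layered scheme of~\cite{TZ22}, which includes a phase modeled on the triangular instance of~\cite{KVV90}. What we add is a nested pattern of edges between consecutive layers.

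\section{Online Fractional Vertex Cover}\label{sec:main}
In this section we prove the lower bound of $\beta$. We write $[n]=\{1,\ldots,n\}$. The two sides of the graph are $\Lside$ and $\Rside$, and $\bar S$ denotes the side opposite to $S$. We begin with two claims. The first concerns the functions of~\cite{WW15}. For $k>1$ and $t\in[0,1]$, let
$$f_k(t)=\left(\frac{k+1}{2}-t\right)^{\frac{k+1}{2k}}\left(\frac{k-1}{2}+t\right)^{\frac{k-1}{2k}},\qquad
\rho_k(t)=\frac{1-t}{f_k(t)},\qquad \alpha_k=f_k(0).$$
We omit the subscript of $f$ and $\rho$ when $k$ is fixed.

\begin{claim}\label{cla:f}
The following statements hold.
\begin{enumerate}
\item[(a)] The function $\rho$ decreases strictly from $\rho(0)=1/\alpha_k$ to $\rho(1)=0$, and $\rho(t)\rho(1-t)<1$.
\item[(b)] For all $z\in[0,1]$, we have $f(1-z)+\int_z^1\rho(t)\,dt=\alpha_k$.
\item[(c)] We have $\min_{k>1}\alpha_k=\alpha_{k^*}=\alpha^*$. Moreover, $\alpha_k\to\infty$ as $k\to\infty$, and $\rho_k(t)\to1$ as $k\to1$ for each $t\in(0,1)$.
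\end{enumerate}
\end{claim}
\begin{proof}
Multiplication and logarithmic differentiation give
$$f(t)f(1-t)=t(1-t)+\frac{k^2-1}{4},\qquad f'(t)=-\frac{t}{f(1-t)}=-\rho(1-t).$$
The first identity gives $\rho(t)\rho(1-t)<1$. The two together give
$\rho'(t)=-\frac{k^2-1}{4f(t)^2f(1-t)}<0$, which proves (a). Integrating the second identity from $0$ to $1-z$ proves (b). For (c), we have
$$\ln\alpha_k=\frac12\ln\frac{k^2-1}{4}+\frac1{2k}\ln\frac{k+1}{k-1},\qquad
\frac{d}{dk}\ln\alpha_k=\frac{1}{2k^2}\left(2k-\ln\frac{k+1}{k-1}\right).$$
The last factor is increasing in $k$, and it vanishes when $k=\coth k$. At that point $\alpha_k=\frac e2\sqrt{k^2-1}=\frac{e}{2\sinh k}$. The two limits are immediate from the definition of $f_k$.
\end{proof}

The second claim concerns the random walk. Fix $k>1$ and an integer $N\ge2$. For $j\in[N]$, let
$$t_j=\frac jN,\qquad \rho_j=\rho(t_j),\qquad p_j=\frac1{1+\rho_j}.$$
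By Claim~\ref{cla:f}(a), we have $p_N=1$ and $1-p_{N-j}<p_j<p_{j+1}$ for all $j\in[N-1]$. Hence there is a unique $s_j\in(0,1)$ such that
\begin{equation}\label{eq:harmonic}
p_j=(1-s_j)\,p_{j+1}+s_j\,(1-p_{N-j}).
\end{equation}
The states of the walk are the pairs $(S,j)$, where $S$ is a side and $j\in[N]$. From $(S,j)$ with $j<N$, the walk moves to $(S,j+1)$ with probability $1-s_j$, and to $(\bar S,N-j)$ with probability $s_j$. On reaching $(S,N)$ it stops, and we say that $S$ \emph{wins} and $\bar S$ \emph{loses}. The \emph{$S$-height} of the state $(S,j)$ is $j$, and the $S$-height of the state $(\bar S,j)$ is $N-j$.

\begin{claim}\label{cla:walk}
The walk stops with probability one, and from $(S,j)$ the side $S$ wins with probability $p_j$. Now suppose that the walk starts in a state of $S$-height at most $j$, from which $S$ wins with probability $\pi$. Then it cannot reach $(S,j')$ for any $j'>j$ without first visiting $(S,j)$, and it visits $(S,j)$ with probability $\pi/p_j$. Here the starting state counts as a visit.
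\end{claim}
\begin{proof}
From every state the walk has a positive probability of stopping within $N$ moves, so it stops with probability one. Give the state $(\Lside,j)$ the value $p_j$ and the state $(\Rside,j)$ the value $1-p_j$. By Equation~\eqref{eq:harmonic}, the value of the current state is a bounded martingale. It ends at $1$ if $\Lside$ wins and at $0$ otherwise, which gives the winning probabilities.

The only moves that increase the $S$-height are those from $(S,i)$ to $(S,i+1)$. The height therefore cannot pass $j$ before a visit to $(S,j)$. In particular, $S$ wins only if $(S,j)$ is visited. The Markov property at the first such visit gives $\pi=\Pr[(S,j)\text{ is visited}]\cdot p_j$.
\end{proof}

Suppose that the walk is at $(S,j)$ with $j<N$. By Claim~\ref{cla:walk}, the probability that it never visits $(S,j+1)$ afterwards is $w_j$, and the probability that it never visits $(\bar S,N-j)$ afterwards is $h_j$, where
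\begin{equation}\label{eq:wh}
w_j=1-\frac{p_j}{p_{j+1}}=\frac{\rho_j-\rho_{j+1}}{1+\rho_j},\qquad
h_j=1-\frac{1-p_j}{p_{N-j}}=\frac{1-\rho_j\rho_{N-j}}{1+\rho_j}.
\end{equation}
Both numbers are positive.

\begin{theorem}\label{thm:main}
Every algorithm for online vertex cover, whether randomized or fractional, has competitive ratio at least $\beta$. This holds even on complete bipartite graphs in which the side of each vertex is announced.
\end{theorem}

\begin{proof}
Consider a deterministic fractional algorithm that is $c$-competitive with additive constant $a$, where $c\ge1$. Besides $N$ and $k$, the construction uses two positive integers $T$ and $M$. We choose $k$ as a function of $N$ below, and we let $M$, $T$ and $N$ tend to infinity in this order.

\medskip
\textbf{Sequence definition:}
Each arriving vertex is adjacent to all earlier vertices on the other side. The vertices come in \emph{groups}. A group $g$ has a side, a \emph{mass} $m_g>0$, a \emph{label} in $[N-1]$, and a \emph{generation} in $\{0,\ldots,T\}$. It consists of $\lceil Mm_g\rceil$ vertices.

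The first group to arrive is the \emph{root}. It has side $\Lside$, mass $1$, label $1$ and generation $0$. We then start the walk at $(\Lside,1)$ and apply the following rules.
\begin{itemize}
\item Consider a group with side $S$, label $i$ and generation less than $T$. For each $j\in\{i,\ldots,N-1\}$, the group is \emph{active} at the first visit to $(S,j)$ after its arrival.
\item When the walk visits $(S,j)$ with $j<N$, one \emph{child} group arrives for every group $g$ that is active at this visit. The child has side $\bar S$, mass $m_gw_j/h_j$ and label $N-j$. Its generation is one more than that of $g$.
\item When the walk stops, let $W$ be the set of vertices on the winning side. Then $|W|$ last vertices, which belong to no group, arrive on the losing side.
\end{itemize}
Every group has at most $N-1$ children, so an input contains at most $N^T$ groups.

The set $W$ is a vertex cover, so $OPT\le|W|$. There is a perfect matching between $W$ and the last vertices, so the algorithm pays at least $|W|$ on these two sets together. It remains to bound what it pays on the groups of the losing side.

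\medskip
\textbf{The primal linear program:}
A \emph{run} $\tau$ is a complete trajectory of the walk. A \emph{history} $\omega$ is an initial segment of a run that ends before the walk stops. Their probabilities are $\Pr[\tau]$ and $\Pr[\omega]$. We identify a child by its parent and the history at which it arrives. A group is \emph{touched} at $\omega$ if, at the last visit of $\omega$, it is active or it arrives as a child. Let $\Lambda(\tau)$ be the set of groups on the losing side of $\tau$. The variables are:
\begin{itemize}
\item $y_{g,\omega}$ -- the average value of the vertices of $g$ just after the arrivals of $\omega$, for $g$ touched at $\omega$.
\item $Y_{g,\tau}$ -- the final average value of the vertices of $g$ in the run $\tau$, for $g\in\Lambda(\tau)$.
\end{itemize}
Since the algorithm is online, $y_{g,\omega}$ does not depend on how $\omega$ continues. As in~\cite{ACR17}, each constraint is named after its dual variable.
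\begin{align*}
\text{min }\ &\sum_\tau\Pr[\tau]\sum_{g\in\Lambda(\tau)}m_gY_{g,\tau}\\
\text{s.t.: }\ &y_{g,\omega}+y_{g',\omega}\ge1&&\text{constraint }x_{g,\omega}&&\forall g\text{ active at }\omega\text{, with child }g'\\
&Y_{g,\tau}\ge y_{g,\omega}&&\text{constraint }z_{g,\omega,\tau}&&\forall g\text{ touched at }\omega,\ \tau\text{ extending }\omega,\ g\in\Lambda(\tau)\\
&y_{g,\omega},Y_{g,\tau}\ge0.
\end{align*}
The constraints $x_{g,\omega}$ hold because every vertex of $g$ is adjacent to every vertex of $g'$. The constraints $z_{g,\omega,\tau}$ hold because values never decrease. The algorithm thus gives a feasible solution, and $\E[ALG]$ is at least $\E[|W|]$ plus $M$ times the value of this solution.

\medskip
\textbf{The dual linear program:}
\begin{align*}
\text{max }\ &\sum_{g,\omega}x_{g,\omega}\\
\text{s.t.: }\ &x_{g,\omega}\le\sum_\tau z_{g,\omega,\tau}&&\text{constraint }y_{g,\omega}&&\forall g\text{ active at }\omega\\
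&x_{g,\omega}\le\sum_\tau z_{g',\omega,\tau}&&\text{constraint }y_{g',\omega}&&\forall g\text{ active at }\omega\text{, with child }g'\\
&\sum_\omega z_{g,\omega,\tau}\le m_g\Pr[\tau]&&\text{constraint }Y_{g,\tau}&&\forall\tau,\ g\in\Lambda(\tau)\\
&x_{g,\omega},z_{g,\omega,\tau}\ge0.
\end{align*}
There are countably many variables. Weak duality still holds, because its proof only rearranges sums of non-negative terms. Hence a feasible dual solution of value $D$ gives
\begin{equation}\label{eq:weak}
\E[ALG]\ge\E[|W|]+MD.
\end{equation}

\textbf{Intuition for the dual variables assignment:}
On an arrival, the Wang--Wong algorithm spends $f(t)$ to raise the lowest neighbors to a common value $t$, and it gives the new vertex the value $1-t$. Suppose that it raises side $S$ by one extra unit at value $t$. If $S$ loses, this unit is wasted. If $S$ wins, it had to be paid anyway, and paying early spares the algorithm $1/f(t)$ new vertices of value $1-t$. The two effects cancel when the odds against $S$ are $\rho(t)$. This explains the choice of $p_j$.

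The value of a vertex on the losing side matters only at the last time it is touched, so we put all the dual weight there. An active group then supplies the fraction $w_j$ of its mass, and its child supplies the fraction $h_j$ of its own. The mass of the child was chosen to make these two amounts equal.

\medskip
\textbf{Formal feasible dual variables assignment:}
For $g$ active at a history $\omega$ that ends in $(S,j)$, let
$$x_{g,\omega}=\Pr[\omega]\,m_g\,w_j.$$
Now let $g$ be a group with side $S$ and label $i$ that is touched at $\omega$, and let $\tau$ extend $\omega$. We set $z_{g,\omega,\tau}=m_g\Pr[\tau]$ in the following two cases, and to $0$ otherwise.
\begin{itemize}
\item The group arrives at $\omega$, and $\tau$ never visits $(S,i)$ afterwards.
\item The group is active at $\omega$, which ends in $(S,j)$, and $\tau$ never visits $(S,j+1)$ afterwards.
\end{itemize}
When $g$ arrives, the $S$-height of the walk is exactly $i$. By Claim~\ref{cla:walk}, the first visits to $(S,i),(S,i+1),\ldots,(S,N)$ after this arrival occur in this order, for as long as they occur. In both cases, therefore, $S$ loses in $\tau$, so the variable $z_{g,\omega,\tau}$ exists. Each case also determines the first of these states that is missed. Hence, for given $g$ and $\tau$, at most one $\omega$ falls under either case. This verifies constraint $Y_{g,\tau}$.

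Next, let $g$ be active at $\omega$, which ends in $(S,j)$, and let $g'$ be its child. By Equation~\eqref{eq:wh},
$$\sum_\tau z_{g,\omega,\tau}=\Pr[\omega]\,m_gw_j=x_{g,\omega},\qquad
\sum_\tau z_{g',\omega,\tau}=\Pr[\omega]\,m_{g'}h_j=x_{g,\omega}.$$
This verifies the remaining constraints.

\medskip
\textbf{Evaluating the goal function:}
Define the \emph{weight} of a group $g$ as $m_g$ times the probability that $g$ arrives and its side wins. Let $\nu_r(i)$ be the total weight of the groups with generation $r$ and label $i$, and regard $\nu_r$ as a row vector indexed by $[N-1]$. Thus $\nu_0=(p_1,0,\ldots,0)$. The expected mass of the winning side is
$$Z=\sum_{r=0}^T\sum_i\nu_r(i),\qquad\text{and}\qquad \E[|W|]\le MZ+N^T.$$
Combining $\E[ALG]\le c\,\E[|W|]+a$ with Inequality~\eqref{eq:weak}, and letting $M\to\infty$, we get
\begin{equation}\label{eq:ratio}
c\ge1+\frac DZ.
\end{equation}

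Consider a group $g$ with side $S$, label $i$, weight $q$ and generation less than $T$. Fix $j\in\{i,\ldots,N-1\}$. By Claim~\ref{cla:walk}, $m_g$ times the probability that $g$ is active in state $(S,j)$ equals $q/p_j$. These visits contribute $qw_j/p_j=q(\rho_j-\rho_{j+1})$ to $D$. Summing over $j$, and using $\rho_N=0$, gives
\begin{equation}\label{eq:D}
D=\sum_{r=0}^{T-1}\sum_i\nu_r(i)\rho_i.
\end{equation}
The side of a child that arrives at such a visit wins with probability $1-p_j$. These children thus have total weight $q\kappa_j$, where
$$\kappa_j=\frac1{p_j}\cdot\frac{w_j}{h_j}\cdot(1-p_j)=\frac{\rho_j(\rho_j-\rho_{j+1})}{1-\rho_j\rho_{N-j}}.$$
Their label is $N-j$. It follows that $\nu_{r+1}=\nu_rQ$, where $Q$ is the $(N-1)\times(N-1)$ matrix
$$Q_{i,N-j}=\begin{cases}\kappa_j&\text{if }j\ge i,\\0&\text{otherwise,}\end{cases}\qquad i,j\in[N-1].$$

We now choose $k$. The spectral radius of $Q$ is continuous in $k$. As $k\to\infty$, all entries of $Q$ tend to $0$ by Claim~\ref{cla:f}(a) and (c). As $k\to1$, the diagonal entry
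$$Q_{1,1}=\frac{\rho_{N-1}^2}{1-\rho_{N-1}\rho_1}$$
tends to infinity by Claim~\ref{cla:f}(c). The spectral radius of a non-negative matrix is at least each diagonal entry. We may therefore fix $k>1$ for which the spectral radius is exactly $1$.

The first row and the first column of $Q$ are positive, so $Q^2$ is positive. By the Perron--Frobenius theorem~\cite[Chapter~8]{HJ13}, the vectors $\nu_0Q^r$ converge to a positive vector $\nu$ with $\nu Q=\nu$. Letting $T\to\infty$ in~\eqref{eq:ratio} and~\eqref{eq:D} gives
\begin{equation}\label{eq:mean}
c\ge1+\frac{\sum_i\nu(i)\rho_i}{\sum_i\nu(i)}.
\end{equation}

To evaluate this average, we apply $Q$ to the column vector $u$ given by $u_i=f(1-t_i)-t_i\rho_i$. Since $f(t_j)=(1-t_j)/\rho_j$, we have
$$u_{N-j}=\frac{(1-t_j)(1-\rho_j\rho_{N-j})}{\rho_j},\qquad\text{so}\qquad
\kappa_ju_{N-j}=(1-t_j)(\rho_j-\rho_{j+1}).$$
Summation by parts yields
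$$(Qu)_i=\sum_{j=i}^{N-1}(1-t_j)(\rho_j-\rho_{j+1})=(1-t_i)\rho_i-\frac1N\sum_{j=i+1}^N\rho_j.$$
Since $\rho$ is decreasing and at most $1/\alpha_k$, Claim~\ref{cla:f}(b) gives
$$\rho_i+u_i-(Qu)_i=f(1-t_i)+\frac1N\sum_{j=i+1}^N\rho_j
\ge f(1-t_i)+\int_{t_i}^1\rho(t)\,dt-\frac1{N\alpha_k}=\alpha_k-\frac1{N\alpha_k}.$$
We multiply by $\nu(i)$ and sum over $i$. The terms involving $u$ cancel, because $\nu Qu=\nu u$. Together with Inequality~\eqref{eq:mean} and $\alpha_k\ge\alpha^*$, this gives
$$c\ge1+\alpha_k-\frac1{N\alpha_k}\ge\beta-\frac1{N\alpha^*}.$$
As $N$ is arbitrary, we conclude that $c\ge\beta$.
\end{proof}

For example, when $N=2$ the matrix $Q$ is the single number $\rho_1^2/(1-\rho_1^2)$. It equals $1$ at $\rho_1=1/\sqrt2$, and Inequality~\eqref{eq:mean} reads $c\ge1+1/\sqrt2$.

\section{Online Integral Vertex Cover}\label{sec:integral}
Theorem~\ref{thm:main} and Appendix~\ref{apx:alg} settle the integral problem on bipartite graphs with announced sides. We now remove the announcement. Taking both endpoints of every edge of a greedy matching is $2$-competitive on all graphs, and we show that this is best possible. Passing to expectations cannot prove such a bound, since fractional algorithms achieve $\beta$. We therefore argue directly.

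\begin{theorem}\label{thm:integral}
If sides are not announced, then every randomized algorithm for online integral vertex cover has competitive ratio at least $2$, even on bipartite graphs.
\end{theorem}

\begin{proof}
Let $q_r=3/(r+3)$. For each $r\ge0$ we construct a random bipartite input $H_r$ with a fixed number $n_r$ of vertices. It has the property that every deterministic algorithm leaves at most $q_rn_r$ vertices outside its cover in expectation.

\medskip
\textbf{Sequence definition:}
The input $H_0$ is a single vertex. To form $H_{r+1}$, we present $K$ independent copies of $H_r$ one after another, where $K$ is large. Let $n=Kn_r$. In each copy, a fresh fair coin selects one of the two sides. We then present $\lceil q_rn/2\rceil$ new vertices, each adjacent to all selected vertices. The result is bipartite, with the selected vertices forming one side.

\medskip
\textbf{Evaluating the cost:}
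Let $U_i$ be the set of vertices of the $i^{th}$ copy that are outside the cover when that copy is complete, and let $X=\sum_i|U_i|$. By induction, the expectation of $|U_i|$ given the earlier copies is at most $q_rn_r$. Hence $X-q_rn$ is at most a sum of $K$ martingale differences, each of variance at most $n_r^2$. It follows that $\E[(X-q_rn)^+]\le n/\sqrt K$.

Let $X'$ be the number of unselected vertices in $\bigcup_iU_i$. Given the copies, $X'$ has mean $X/2$ and variance at most $Kn_r^2$. Thus $\E[|X'-X/2|]\le n/\sqrt K$.

If all new vertices end up in the cover, then at most $X$ vertices are outside it. Otherwise all selected vertices are in the cover, and at most $X'+\lceil q_rn/2\rceil$ vertices are outside it. Both quantities are at most
$$q_rn+1+(X-q_rn)^++|X'-X/2|.$$
Since $1\le n/\sqrt K$ and $n_{r+1}\ge(1+q_r/2)n$, the expected fraction of vertices outside the cover is at most
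$$\frac{q_r+3/\sqrt K}{1+q_r/2}.$$
As $K\to\infty$ this tends to $3/(r+4.5)$, so it is below $q_{r+1}$ for large $K$. This completes the induction.

By averaging over its random choices, every randomized algorithm has expected cost at least $(1-q_r)n_r$ on $H_r$. The smaller side is a cover, so $OPT\le n_r/2$. The theorem follows because $q_r\to0$ and $n_r\to\infty$.
\end{proof}

\section{Fully Online Matching}\label{sec:fully}
In this section, each vertex arrives with its edges to the vertices that are present, and it departs at some later time. A fractional algorithm may increase the amount $x_e$ on an edge $e$ until it has processed the departure of the first endpoint of $e$. The total amount at each vertex may not exceed $1$, and the objective is $\sum_ex_e$. The dual solution again comes from martingales on a tree of inputs.

\begin{theorem}\label{thm:fully}
No randomized or fractional algorithm for fully online matching has a competitive ratio greater than
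$$1-\frac{\varphi e^\varphi\ln(1/\varphi)}{1+\varphi}<0.6094,\qquad\text{where }\varphi=0.41.$$
This holds even on bipartite graphs.
\end{theorem}

\begin{proof}
Let $b$ be a large integer, and let $\gamma=1-1/b$ and $K=\lfloor\varphi b\rfloor$. Let $H$ be the largest integer with $\gamma^H\ge K/b$. As $b\to\infty$, we have
\begin{equation}\label{eq:limits}
K/b\to\varphi,\qquad\gamma^K\to e^{-\varphi},\qquad\gamma^H\to\varphi,\qquad H/b\to\ln(1/\varphi).
\end{equation}
In particular, $H>K$ for large $b$.

\medskip
\textbf{Sequence definition:}
The input consists of many rounds. Each round starts with $Kb^{H-1}$ \emph{old} vertices present. For the first round, these arrive as isolated vertices.

A round introduces a set $V$ of $b^H$ vertices, which we view as the leaves of a complete $b$-ary tree of height $H$. The leaves below a node of depth $i$ form a \emph{cluster} of depth $i$. By a fixed rule, we assign $b^{H-i-1}$ old vertices to each cluster of each depth $i<K$, using every old vertex once. When a vertex of $V$ arrives, it is adjacent to the old vertices assigned to the clusters that contain it.

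The cluster of depth $0$ is \emph{live}. Stage $i$, for $i=0,\ldots,H-1$, has two parts.
\begin{itemize}
\item First, each live cluster of depth $i$ is processed. If $i<K$, its old vertices depart. If $i\ge K$, then $b^{H-i-1}$ \emph{new} vertices arrive, adjacent to the whole cluster, and they depart at once.
\item Then, in each live cluster of depth $i$, one uniformly random child cluster is \emph{discarded}. The other $b-1$ child clusters become live.
\end{itemize}
The live clusters of depth $H$ are single vertices, which we call \emph{survivors}. There are $\gamma^Hb^H\ge Kb^{H-1}$ of them.

After the last stage, each old vertex that is still present receives a pendant neighbor, and both depart. Then $Kb^{H-1}$ survivors, chosen by a fixed rule, become the old vertices of the next round, and the rest of $V$ departs. After the last round, all remaining vertices depart.

The graph is bipartite: the sets $V$ alternate between the sides, new vertices lie opposite to $V$, and pendant vertices lie on the side of $V$. Offline, we match the vertices that depart from a live cluster to its discarded child, and we match the other old vertices to their pendant neighbors. No survivor is used in its own round, and all old and new vertices are matched. Each round therefore contributes
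\begin{equation}\label{eq:opt}
b^H\left(\frac Kb+\sum_{i=K}^{H-1}\frac{\gamma^i}b\right)=b^H\left(\frac Kb+\gamma^K-\gamma^H\right)
\end{equation}
to $OPT$.

\medskip
\textbf{The primal linear program:}
A history $\omega$ lists the random choices made up to some point, and a run $\tau$ lists all of them. An edge is \emph{due} at $\omega$ if its first endpoint departs while the choices made so far are exactly $\omega$. For a deterministic algorithm, the final amount on such an edge $e$ depends only on $\omega$, and we denote it by $x_{e,\omega}$.
\begin{align*}
\text{max }\ &\sum_\omega\Pr[\omega]\sum_{e\text{ due at }\omega}x_{e,\omega}\\
\text{s.t.: }\ &\sum_{\omega\text{ in }\tau}\ \sum_{e\ni v\text{ due at }\omega}x_{e,\omega}\le1&&\text{constraint }P_{v,\tau}&&\forall\tau\text{ and every vertex }v\text{ of }\tau\\
&x_{e,\omega}\ge0.
\end{align*}

\textbf{The dual linear program:}
We scale the dual variables by $\Pr[\tau]$ and view $P_v$ as a random variable, the \emph{price} of $v$.
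\begin{align*}
\text{min }\ &\E\Big[\sum_vP_v\Big]\\
\text{s.t.: }\ &\E[P_u+P_v\mid\omega]\ge1&&\text{constraint }x_{e,\omega}&&\forall e=\{u,v\}\text{ due at }\omega\\
&P_v\ge0.
\end{align*}
By weak duality, $\E[ALG]$ is at most the value of any feasible dual solution.

\medskip
\textbf{Formal feasible dual variables assignment:}
Let $\theta=\gamma^H/(1+\gamma^H)$ and $\theta_i=\theta\gamma^{-i}$, so that $\theta_0\le\cdots\le\theta_H=1-\theta$. The prices are as follows.
\begin{itemize}
\item An old vertex assigned to a cluster of depth $i$ has price $1-\theta_i$ if that cluster becomes live, and price $1$ otherwise.
\item A new vertex of stage $i$ has price $1-\theta_i$.
\item A survivor that does not become an old vertex has price $1-\theta$.
\item Pendant vertices, and vertices of $V$ that do not survive, have price $0$.
\end{itemize}
A cluster of depth $i$ becomes live with probability $\gamma^i$. At the start of a round, every old vertex thus has conditional expected price $1-\gamma^i\theta_i=1-\theta$. Consequently, every survivor has conditional expected price $\theta_H$ at the end of its own round, whether or not it is reused. In the first part of stage $i$, a vertex in a live cluster of depth $i$ therefore has conditional expected price $\gamma^{H-i}\theta_H=\theta_i$.

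An edge that is due in stage $i$ joins such a vertex to a vertex of price $1-\theta_i$. Every other edge is due after the last stage of its round, and it has an old endpoint whose price is by then known to be $1$. All dual constraints hold.

\medskip
\textbf{Evaluating the goal function:}
The old vertices of the first round contribute an amount that does not depend on the number of rounds. Apart from this, the set $V$ and the new vertices of each round contribute
\begin{equation}\label{eq:price}
b^H\left(\theta+\sum_{i=K}^{H-1}\frac{\gamma^i}b(1-\theta_i)\right)=b^H\left(\theta+\gamma^K-\gamma^H-\theta\cdot\frac{H-K}b\right).
\end{equation}
Letting the number of rounds grow bounds the competitive ratio by the quotient of~\eqref{eq:price} and~\eqref{eq:opt}. As $b\to\infty$, we have $\theta\to\varphi/(1+\varphi)$, and by~\eqref{eq:limits} the quotient tends to
$$e^\varphi\left(\frac\varphi{1+\varphi}+e^{-\varphi}-\varphi-\frac\varphi{1+\varphi}\Big(\ln\frac1\varphi-\varphi\Big)\right)=1-\frac{\varphi e^\varphi\ln(1/\varphi)}{1+\varphi}=0.60934\ldots\qedhere$$
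\end{proof}

\section{Conclusions}
Under general vertex arrivals, the optimal competitive ratio of online vertex cover is $\beta=1.90076\ldots$ for fractional covers, and also for integral covers of bipartite graphs with announced sides. For integral covers without this information it is $2$. The tight dual solution was obtained by turning the trade-offs made by a known algorithm into the odds of a random walk, and this step may help with other primal-dual algorithms whose optimality is unknown. The optimal ratio of fully online matching remains open.

\appendix
\section*{Appendix}
\section{The Matching Upper Bound of Wang and Wong}\label{apx:alg}
For completeness, we recall the algorithm of~\cite{WW15} and its analysis. Let $k=k^*$. When a vertex $v$ arrives, choose the largest $t\in[0,1]$ such that
$$\Delta:=\sum_{u\text{ adjacent to }v}(t-y_u)^+\le f(t).$$
Raise the value of each neighbor to at least $t$, and set $y_v=1-t$. By continuity, either $\Delta=f(t)$ or $t=1$. In both cases the cost of the step is $\Delta+1-t=\Delta(1+\rho(t))$.

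Let $y^*$ be an optimal fractional cover of the final graph, with values in $[0,1]$. We charge a fraction $y^*_v$ of the cost of the step to $v$. This charge is at most $y^*_v(f(t)+1-t)$. We charge the rest to the neighbors, in proportion to their increases. Since $1-y_v^*\le y_u^*$ and $\rho$ is decreasing, a neighbor $u$ raised from $t_0$ to $t$ is charged at most $y^*_u\int_{t_0}^t(1+\rho(s))\,ds$. By Claim~\ref{cla:f}(b), a vertex $v$ with initial value $z$ is charged in total at most
$$y^*_v\left(f(1-z)+z+\int_z^1(1+\rho(s))\,ds\right)=y_v^*(1+\alpha^*)=\beta y^*_v.$$
The algorithm is therefore $\beta$-competitive on every graph.

If the graph is bipartite with announced sides, draw a threshold $\xi$ uniformly from $(0,1)$ in advance. Add a vertex of $\Lside$ to the cover once its value reaches $\xi$, and add a vertex of $\Rside$ once its value reaches $1-\xi$. Every edge is covered, and each vertex $v$ is chosen with probability $y_v$.

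\end{document}
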